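\documentclass[11pt,reqno,a4paper]{article}
\usepackage[left=3cm,right=3cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\textit{#1}}

\begin{document}

\title{Pathwise uniqueness for interacting diffusions on the orthant and applications to mutually catalytic branching}
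\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study countable systems of diffusions in $[0,\infty)^d$ of the form
\[
dX^i_t=\Big(\sum\nolimits_jA_{ij}X^j_t+b_i(X^i_t)\Big)dt+\sigma_i(X^i_t)\,dW^i_t ,
\]
where the noise has a square-root singularity on each face and vanishes at the vertex. The main example is the mutually catalytic branching model of Dawson and Perkins on the lattice, for which uniqueness has been known only in law, through self-duality. We prove pathwise uniqueness and strong existence, for all tempered initial states and without any Feller-type condition at the boundary. The proof uses no duality. It therefore also covers unequal migration rates, state-dependent branching rates, and any number of types that all catalyse one another. Our argument resembles the treatment by Hocquet and Vogler of mean field equations that are monotone on an invariant convex set, but replaces the Euclidean distance by a gauge that does not increase under immigration. We also obtain H\"older dependence on the initial state with any exponent below one, and pathwise propagation of chaos at rate $N^{-1/2}$.
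\end{abstract}

{\small
\noindent\textit{Mathematics Subject Classification (2020) ---} 60H10, 60K35, 60J80

\noindent\textit{Keywords and phrases ---} pathwise uniqueness, mutually catalytic branching, symbiotic branching, interacting diffusions, propagation of chaos\par}

\tableofcontents

\section{Introduction}

\subsection*{Motivations}

In 1998, Dawson and Perkins \cite{DP98} introduced a model of two populations that migrate on $\Z^\nu$, each of which branches at a rate proportional to the local mass of the other. If $X^{i,k}_t\ge0$ is the mass of type $k\in\{1,2\}$ at the site $i$, the equations read
\begin{equation}\label{MCB}
dX^{i,k}_t=\mu_k\sum_{j\in\Z^\nu}\pi(j-i)\big(X^{j,k}_t-X^{i,k}_t\big)dt+\sqrt{\gamma_kX^{i,1}_tX^{i,2}_t}\;dB^{i,k}_t .
\end{equation}
Here:
\begin{itemize}
\item $\pi$ is the step distribution of a random walk, and $\mu_1,\mu_2>0$ are migration rates;
\item $\gamma_1,\gamma_2>0$ are branching rates;
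\item the pairs of Brownian motions $(B^{i,1},B^{i,2})$ are independent for different sites, and have correlation $\varrho\in[-1,1]$.
\end{itemize}
The original model has $\mu_1=\mu_2$, $\gamma_1=\gamma_2$ and $\varrho=0$. A general $\varrho$ gives the symbiotic branching model of Etheridge and Fleischmann \cite{EF}. The interaction destroys the branching property, and the diffusion coefficient is not Lipschitz, so uniqueness has been a basic difficulty from the start.

\subsection*{Uniqueness in law}

For the original model, uniqueness in law follows from the self-duality found by Mytnik \cite{My}, see also \cite{DP98,EF}. This identity depends on the exact form of the coefficients. It is not available when the types migrate at different rates, when $\gamma_k$ depends on the state, or when there are more than two types.

Perturbation methods give uniqueness in law for finite and countable systems with positive branching rates \cite{ABBP,BP}. They also apply to finite catalytic networks whose drift points strictly inward \cite{DP06,Kl}. Neither setting contains \eqref{MCB}. For general two-type diffusion coefficients, the well-posedness of the infinite system is one of the missing steps in the renormalization program of \cite{DGHSS}.

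\subsection*{Pathwise uniqueness}

The method of Yamada and Watanabe \cite{YW} was extended to infinite systems by Shiga and Shimizu \cite{SS}. It requires the noise coefficient of each coordinate to depend on that coordinate alone. This covers the degenerate cases $\varrho=\pm1$ of \eqref{MCB} with equal rates, where $X^{i,1}\mp X^{i,2}$ is deterministic.

For genuinely coupled square roots, the results we know of are finite-dimensional. Dawson, Fleischmann and Xiong \cite{DFX} and He \cite{He} treat catalytic diffusions without migration, in which a type that dies out never returns. Xiong and Xu \cite{XX} recently considered cyclically catalytic diffusions whose drift is strong, relative to the noise, near the boundary. Lower bounds on the drift also appear in the work of Swart \cite{Sw} and DeBlassie \cite{DB} on the unit ball. For the simplex, see \cite{GM}.

No such bound holds in \eqref{MCB}. Near zero, $X^{i,1}$ behaves like a time-changed squared Bessel process of dimension $4I/(\gamma_1X^{i,2})$, where $I$ is the inflow from the other sites. This dimension is random and can be arbitrarily small. Moreover, both types may be initially absent from large regions. To the best of our knowledge, it has remained open whether the Dawson--Perkins model is pathwise unique, and whether it has a strong solution. We answer both questions positively (Theorem \ref{thm:main} and Corollary \ref{cor:MCB}).

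\subsection*{Monotonicity under a constraint}

Our scheme has parallels in the work of Hocquet and Vogler \cite{HV} on the control of FitzHugh--Nagumo networks. They freeze the interaction and ask only for a one-sided estimate, valid on a convex set that the dynamics preserves. In their example the synaptic term can be dropped from this estimate, because the constraint fixes its sign. The remaining dependence on the other particles has a state-dependent Lipschitz constant, which a priori bounds keep under control. Each of these features has a counterpart here.
\begin{itemize}
\item (Constraint) -- Solutions stay in the orthant. After a rescaling, each site receives an input which is unbounded but nonnegative.
\item (One-sided estimate) -- We build a gauge for the distance between two states, which does not increase when mass is added to both. The part of the input that two solutions have in common can then be dropped.
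\item (State-dependent interaction) -- In this gauge, site $j$ acts on site $i$ with a Lipschitz constant given by a small power of the ratio of their masses. The time integral of this ratio is only logarithmically large, since migration fills a site that is much emptier than its neighbours.
\end{itemize}

In \cite{HV} a cut-off makes the noise Lipschitz, and the Euclidean distance suffices. The gauge, which has to absorb the square roots, is the main new ingredient. It contains smoothed absolute values, as in \cite{YW}. Adding to the Euclidean distance a term that measures the direction normal to the boundary is an idea of \cite{Sw,DB}. In those papers the singular It\^o correction is compensated by the drift. We compensate it instead by the concavity of a power $p<1$, so that no drift is needed. Moments of order below one are handled as in the stochastic Gronwall lemma of Scheutzow \cite{Sc}.

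\subsection*{Organization of the paper}

Section \ref{sec:prelim} contains the assumptions, examples and main statements. Section \ref{sec:one} proves a stability estimate for a single site with arbitrary inputs. We deduce the well-posedness of the network in Section \ref{sec:well}, and propagation of chaos in Section \ref{sec:chaos}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and settings}

We fix a horizon $T>0$, integers $d,n\ge1$, a finite or countable set of sites $\Lambda$, and constants $L\ge1$, $c_0\in(0,1)$. We write $\C:=[0,\infty)^d$. For $x\in\R^d$ we put $|x|:=\sum_k|x_k|$, a norm that is additive on $\C$. The Euclidean norm and scalar product are denoted by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The processes $W^i$, $i\in\Lambda$, are independent $n$-dimensional Brownian motions with respect to a filtration satisfying the usual conditions.

We will use Lenglart's inequality \cite[Prop.~IV.4.7]{RY} in the following form. Let $\Xi,G\ge0$ be continuous and adapted, with $G$ nondecreasing. Suppose that $\Xi\le G+M$ for a continuous local martingale $M$ with $M_0=0$. Then, for $a\in(0,1)$ and any stopping time $\tau\le T$,
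\begin{equation}\label{lenglart}
\e\sup_{t\le\tau}\Xi_t^a\le\frac{2-a}{1-a}\,\e\,G_\tau^a .
\end{equation}

\subsection{Network dynamics}

We consider the system
\begin{equation}\label{state}
dX^i_t=\Big(\sum_{j\in\Lambda}A_{ij}X^j_t+b_i(X^i_t)\Big)dt+\sigma_i(X^i_t)\,dW^i_t,\qquad X^i_0=x^i,\quad i\in\Lambda,
\end{equation}
where $A_{ij}\in\R^{d\times d}$, $b_i\colon\C\to\R^d$ and $\sigma_i\colon\C\to\R^{d\times n}$.

\begin{assumption}[Migration]\label{ass:mig}
There are numbers $a_{ij}\ge0$, weights $\phi_i>0$ and an exponent $\alpha\in(0,1)$ such that, for all $i,j\in\Lambda$:
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $A_{ij}$ has nonnegative entries, and each of its column sums lies in $[c_0a_{ij},a_{ij}]$;
\item\label{M2} $\sum_l\phi_l\le L$, \ $\sum_la_{il}\le L$ \ and \ $\sum_l\phi_la_{lj}^\alpha\le L\phi_j$.
\end{enumerate}
\end{assumption}

Since $a_{ij}\le L$, it follows that
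\begin{equation}\label{weights}
\sum_i\phi_ia_{ij}^{\alpha'}\le L^2\phi_j\qquad\text{for all }\alpha'\in[\alpha,1].
\end{equation}
Following \cite{LS}, we take as state space
\[
E:=\Big\{\mathbf x=(x^i)\in\C^\Lambda:\ |\mathbf x|_\phi:=\sum\nolimits_i\phi_i|x^i|<\infty\Big\}.
\]
A \emph{solution} from $\mathbf x\in E$ is a family $X=(X^i)$ of continuous adapted $\C$-valued processes which satisfies $\int_0^T|X_t|_\phi\,dt<\infty$ and \eqref{state} almost surely. It is \emph{strong} if it is adapted to the augmented filtration of $(W^i)_{i\in\Lambda}$.

\begin{example}[Random walk migration]\label{ex:mig}
The drift in \eqref{MCB} corresponds to $A_{ij}=\pi(j-i)\,\mathrm{diag}(\mu_k)$ and $b_i(x)=-\mathrm{diag}(\mu_k)x$. Condition \ref{M1} holds with $a_{ij}=\pi(j-i)\max_k\mu_k$ and $c_0$ small. If $\pi$ has finite range, \ref{M2} holds for $\phi_i=e^{-\lambda|i|}$ with any $\lambda>0$ and $L$ large. Thus all initial states of at most exponential growth are allowed.

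More generally, let $\Lambda$ be a countable abelian group and suppose that $S:=\sum_j\pi(j)^\alpha<\infty$. Given any positive summable $\phi^0$, the weights $\phi:=\sum_{l\ge0}(2S)^{-l}\phi^0*(\pi^\alpha)^{*l}$ are summable and satisfy $\phi*\pi^\alpha\le2S\phi$, which gives \ref{M2}. By H\"older's inequality, this includes every $\pi$ on $\Z^\nu$ with a moment of some positive order.
\end{example}

\subsection{Orthant constraint}

The next assumption makes the coefficients compatible with the constraint $X^i_t\in\C$.

\begin{assumption}[Behaviour on the faces]\label{ass:face}
For every $i\in\Lambda$, $x,y\in\C$ and $k\le d$,
\[
|b_i(0)|\le L,\qquad|b_i(x)-b_i(y)|\le L|x-y|,\qquad b_i(x)_k\ge0\ \text{ if }x_k=0 .
\]
Moreover, the rows of each $\sigma=\sigma_i$ have the form
\begin{equation}\label{rows}
\sigma^k(x)=\sqrt{x_k}\,\theta_k(x),\qquad\theta_k\colon\C\to\R^n .
\end{equation}
\end{assumption}

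Comparing $x$ with its projection on the face $\{x_k=0\}$, we see that
\begin{equation}\label{b_pos}
b_i(x)+Lx\in\C\qquad\text{for all }x\in\C .
\end{equation}

\subsection{Regularity assumptions and main results}

\begin{assumption}[Catalytic noise]\label{ass:noise}
Every $\sigma_i$ belongs to the class $\D$ of coefficients of the form \eqref{rows} with the following two properties.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} -- (regularity in the square roots) -- For all $k$ and all $x,y\in\C$,
\[
\theta_k(0)=0,\qquad\|\theta_k(x)-\theta_k(y)\|\le L\sum\nolimits_l|\sqrt{x_l}-\sqrt{y_l}| .
\]
\item\label{D2} -- (rare types are catalysed) -- If $x,\xi\in\C$ and $\xi_k=0$ whenever $x_k>c_0|x|$, then
\[
\Big\|\sum\nolimits_k\xi_k\theta_k(x)\Big\|\ge c_0\sqrt{|x|}\,|\xi| .
\]
\end{enumerate}
\end{assumption}

Condition \ref{D1} gives $\|\theta_k(x)\|\le L\sqrt{d|x|}$, so $\sigma$ is continuous with linear growth. The class $\D$ is scale invariant:
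\begin{equation}\label{scaling}
\sigma\in\D,\ \lambda>0\quad\Longrightarrow\quad\lambda\sigma(\cdot/\lambda)\in\D .
\end{equation}

In the examples below, a \emph{rate} is a locally Lipschitz function $\gamma$ on $\C\setminus\{0\}$ with values in a compact interval $[\gamma_-,\gamma_+]\subset(0,\infty)$, such that $|x|\,\|\nabla\gamma(x)\|$ is bounded. Positive constants are rates, and so are positive Lipschitz functions of the frequencies $x/|x|$. For a rate $\gamma$, the function $\sqrt{\gamma(x)x_l}$ has a bounded gradient in the variables $(\sqrt{x_1},\dots,\sqrt{x_d})$. This gives \ref{D1} in all three examples.

\begin{example}[Mutually catalytic and symbiotic branching]\label{ex:two}
Let $d=n=2$, let $e_1,e_2$ be unit vectors with $\langle e_1,e_2\rangle=\varrho$, and let $\gamma_1,\gamma_2$ be rates. The noise in \eqref{MCB} is given by
\[
\theta_1(x)=\sqrt{\gamma_1(x)x_2}\;e_1,\qquad\theta_2(x)=\sqrt{\gamma_2(x)x_1}\;e_2 .
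\]
If $c_0<1/2$ and $x\ne0$, at most one index satisfies $x_k\le c_0|x|$. For this index $\|\theta_k(x)\|^2\ge\gamma_-|x|/2$. Hence \ref{D2} holds for small $c_0$, whatever the value of $\varrho$.
\end{example}

\begin{example}[Complete catalytic networks]\label{ex:many}
Let $d=n\ge2$ and $\theta_k(x)=(\sum_{l\ne k}\gamma_{kl}(x)x_l)^{1/2}e_k$, with rates $\gamma_{kl}$ and orthonormal vectors $e_k$. For $c_0\le1/2$ and $\xi$ as in \ref{D2}, we have $\|\sum_k\xi_k\theta_k(x)\|^2\ge\gamma_-|x|\,\|\xi\|^2/2$.
\end{example}

\begin{example}[Stepping stone models with state-dependent resampling]\label{ex:stone}
Let $(e_{kl})_{k<l}$ be orthonormal, put $e_{lk}=-e_{kl}$, and let $\gamma_{kl}=\gamma_{lk}$ be rates. The choice $\theta_k(x)=\sum_{l\ne k}\sqrt{\gamma_{kl}(x)x_l}\,e_{kl}$ gives Wright--Fisher noise, which preserves $|x|$. Let $c_0<1/d$, and let $x_l$ be the largest coordinate of $x\ne0$. Then $\xi_l=0$ in \ref{D2}, and the components along the vectors $e_{kl}$ give $\|\sum_k\xi_k\theta_k(x)\|^2\ge\gamma_-|x|\,\|\xi\|^2/d$.
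\end{example}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:mig}--\ref{ass:noise} hold. For every $\mathbf x\in E$, the system \eqref{state} has a strong solution, and solutions are pathwise unique and unique in law.

Furthermore, for $q\in(\alpha,1)$, $\beta\in(0,1)$ and $R>0$ there is a constant $C$ with the following property. If $X,Y$ are solutions driven by the same Brownian motions, from initial states with $|\mathbf x|_\phi,|\mathbf y|_\phi\le R$, then
\begin{equation}\label{holder}
\sum_i\phi_i\,\e\sup_{t\le T}|X^i_t-Y^i_t|^q\le C\Big(\sum_i\phi_i|x^i-y^i|^q\Big)^\beta .
\end{equation}
\end{theorem}

Examples \ref{ex:mig} and \ref{ex:two} then settle the questions raised in the introduction.

\begin{corollary}\label{cor:MCB}
Let $\pi$ have finite range. Let $\mu_1,\mu_2>0$, $\varrho\in[-1,1]$ and $\lambda>0$, and let $\gamma_1,\gamma_2$ be rates. From every nonnegative initial state with $\sum_ie^{-\lambda|i|}|x^i|<\infty$, the system \eqref{MCB} has a strong solution. It is pathwise unique among nonnegative solutions such that $\int_0^T\sum_ie^{-\lambda|i|}|X^i_t|\,dt<\infty$ almost surely.
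\end{corollary}

As far as we know, even uniqueness in law is new when $\mu_1\ne\mu_2$, for general rates $\gamma_k$, and in Example \ref{ex:many} with $d\ge3$.

\begin{remark}
Condition \ref{D2} excludes the cyclic noise $\sqrt{x_kx_{k+1}}$ of \cite{FX} with three or more types, and we make no claim about uniqueness for that model. The estimate \eqref{holder} is false for it. Indeed, take one site, $d=3$, no drift, and the initial states $(\eps,0,1)$ and $(0,0,1)$. The second solution is constant, while the third coordinate of the first one fluctuates at order $\sqrt\eps$.
\end{remark}

Our second result concerns the mean field limit. Given $\sigma\in\D$, $\mu>0$ and $x\in\C\setminus\{0\}$, consider for $i=1,\dots,N$
\begin{equation}\label{MF}
\left\{\begin{aligned}
dX^{N,i}_t&=\mu(\overline X^N_t-X^{N,i}_t)\,dt+\sigma(X^{N,i}_t)\,dW^i_t,&X^{N,i}_0&=x,\\
dY^i_t&=\mu(x-Y^i_t)\,dt+\sigma(Y^i_t)\,dW^i_t,&Y^i_0&=x,
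\end{aligned}\right.
\end{equation}
where $\overline X^N:=\frac1N\sum_jX^{N,j}$. Theorem \ref{thm:main} applies to both lines. Since $\e Y^i_t=x$, the process $Y^i$ solves the McKean--Vlasov equation with drift $\mu(\e Y^i_t-Y^i_t)$. For mutually catalytic branching, convergence in law to this limit is part of the analysis of Cox, Dawson and Greven \cite{CDG}. We obtain it along paths, at the central limit rate.

\begin{theorem}\label{thm:chaos}
For every $q\in(0,1)$ there is a constant $C$, independent of $N$ and $i$, such that
\[
\e\sup_{t\le T}|X^{N,i}_t-Y^i_t|^q\le CN^{-q/2}.
\]
\end{theorem}

\section{The one-site equation}\label{sec:one}

In this section we freeze the interaction and regard it as a given input with values in $\C$. Throughout, $\eta\in(0,1)$ is fixed and $p:=1/(1+\eta)$.

\subsection{A monotone gauge}

Given $\sigma\in\D$ and $x,y\in\C$, let $\Sigma$ be the $2d\times n$ matrix obtained by stacking $\sigma(x)$ and $\sigma(y)$. For a smooth function $F(x,y)$ we set
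\[
\sS F:=\Sigma^\dagger\nabla F\in\R^n,\qquad\sA F:=\tfrac12\mathrm{tr}(\Sigma\Sigma^\dagger\nabla^2F),
\]
where $\dagger$ denotes transposition. These are the noise coefficient and the It\^o correction of $F$ along two solutions with the same Brownian motion. In particular,
\[
\sA(FG)=F\sA G+G\sA F+\langle\sS F,\sS G\rangle,\qquad
\sA\psi(F)=\psi'(F)\sA F+\tfrac12\psi''(F)\|\sS F\|^2 .
\]
We use the coordinates $z:=x+y$ and $u:=x-y$, together with an auxiliary variable $\zeta$ on which $\sS$ and $\sA$ do not act. For $0<\delta\le\eps\le\zeta$ we put
\[
m:=|z|+d\eps,\qquad w:=(\zeta^2+\|u\|^2)^{1/2},\qquad
B_\delta:=\{z\in\C:0<z_k<\delta\text{ for some }k\}.
\]

\begin{lemma}\label{lem:gauge}
There is a constant $C=C(d,L,c_0,\eta)$ and, for all $0<\delta\le\eps$, a smooth function $\Phi(z,u,\zeta)$ on $\C\times\R^d\times[\eps,\infty)$ such that:
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $C^{-1}wm^{-\eta}\le\Phi\le Cwm^{-\eta}$, and $|\partial_\zeta\Phi|+|\partial_{u_k}\Phi|\le Cm^{-\eta}$ for all $k$;
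\item\label{G2} $\partial_{z_k}\Phi\le0$ for all $k$;
\item\label{G3} for every $\sigma\in\D$ and all $x,y\in\C$,
\[
\sA(\Phi^p)\le C\Phi^p+C\Phi^{p-1}m^{1-\eta}\one_{B_\delta}(z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa\in(0,c_0]$ be a small number, to be fixed in Step 4, and put $\lambda_0:=\eta\kappa^2/(4d)$. Since $\int_0^{\lambda_0}df/f=\infty$, we can find $\lambda_1\in(0,\lambda_0)$ and a smooth nonincreasing function $\chi\colon[0,\infty)\to[0,1]$ with
\begin{equation}\label{chi}
\chi=1\text{ on }[0,\lambda_1],\qquad\chi=0\text{ on }[\lambda_0,\infty),\qquad f|\chi'(f)|\le\frac{\eta\kappa}{8d^2}.
\end{equation}
Define
\[
f_k:=\frac{z_k+\eps}{m},\qquad h_k:=\frac{z_k+\delta}{m},\qquad g_k:=\frac{h_kw}{\kappa},\qquad v_k:=(u_k^2+g_k^2)^{1/2},
\]
so that $0<h_k\le f_k\le1$. The gauge is $\Phi:=VP$, where
\[
V:=\kappa w+\sum_k\chi(f_k)v_k,\qquad
P:=\prod_k(z_k+\eps+\lambda_0m)^{-\eta/d}=m^{-\eta}\prod_k(f_k+\lambda_0)^{-\eta/d}.
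\]
Call an index $k$ \emph{rare} if $f_k\le\lambda_0$. Only rare indices contribute to the sum in $V$ and to its derivatives. They satisfy $h_k\le\kappa^2$ and $v_k\le2w$. Therefore
\begin{equation}\label{V_w}
\kappa w\le V\le(1+2d)w .
\end{equation}

Within this proof, $C$ denotes constants that depend only on $d,L,c_0$. Constants $C_*$ may depend in addition on $\eta,\kappa,\chi$. Neither depends on $\eps,\delta,\zeta$.

\step{Step 1: first derivatives.}
The factor $P$ is comparable to $m^{-\eta}$ and does not depend on $(u,\zeta)$. As functions of $(u,\zeta)$, $w$ is $1$-Lipschitz, and $v_k$ is $2$-Lipschitz for rare $k$. With \eqref{V_w} this gives \ref{G1}.

Next, we have
\[
m\,\partial_{z_l}f_k=\one_{k=l}-f_k\ge-f_k,\qquad m\,\partial_{z_l}h_k\le\one_{k=l}.
\]
Using $\chi'\le0$, \eqref{chi} and \eqref{V_w}, we find
\[
m\,\partial_{z_l}\log V\le\frac1V\Big(\sum_kf_k|\chi'(f_k)|v_k+\chi(f_l)\frac w\kappa\Big)
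\le\frac{\eta}{4d}+\frac{\one_{f_l\le\lambda_0}}{\kappa^2}.
\]
Each of the last two terms is at most $\eta/(2d(f_l+\lambda_0))$. For the first, this is because $f_l+\lambda_0\le2$. For the second, it follows from the definition of $\lambda_0$. On the other hand, every factor of $P$ decreases in $z_l$, and the factor with index $l$ gives
\[
m\,\partial_{z_l}\log P\le-\frac{\eta}{d(f_l+\lambda_0)}.
\]
Adding the two bounds proves \ref{G2}.

\step{Step 2: elementary bounds.}
Since $\Phi$ is even in $u$, it suffices to prove \ref{G3} at points where $|x|\ge|y|$. Put
\[
r_k:=\sqrt m\,|\sqrt{x_k}-\sqrt{y_k}|,\qquad r:=\sum_kr_k,\qquad\hat\theta_k:=\theta_k(x)/\sqrt m .
\]
We have
\begin{equation}\label{r_bounds}
r_k^2\le m|u_k|,\qquad z_kr_k^2\le mu_k^2 .
\end{equation}
Hence $f_kr_k^2\le u_k^2+\eps|u_k|\le2w^2$. Thus $r_k\le C_*w$ whenever $f_k\ge\lambda_1$, and
\begin{equation}\label{r_rare}
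\sum_k\chi(f_k)r_k\ge r-C_*w .
\end{equation}

The functions $u_k,z_k,m$ are affine, so $\sA$ annihilates them. Write
\[
\sS u_k=(\sqrt{x_k}-\sqrt{y_k})\theta_k(x)+\sqrt{y_k}\,(\theta_k(x)-\theta_k(y)).
\]
Condition \ref{D1} gives
\begin{equation}\label{Su}
\|\hat\theta_k\|\le C,\qquad\|\sS u_k-\mathrm{sgn}(u_k)r_k\hat\theta_k\|\le L\sqrt{h_k}\,r .
\end{equation}
In particular $\|\sS u_k\|\le Cr$, and therefore
\begin{equation}\label{Sw}
\|\sS w\|\le Cr,\qquad|\sA w|\le Cr^2/w .
\end{equation}
We also have $\|\sS z_k\|\le C\sqrt{z_km}$ and $\|\sS m\|\le Cm$. Since
\[
\sS h_k=\frac{\sS z_k-h_k\sS m}{m},\qquad\sA h_k=-\frac{\langle\sS h_k,\sS m\rangle}{m},
\]
it follows that
\begin{equation}\label{Sh}
\|\sS h_k\|\le C\sqrt{h_k},\qquad|\sA h_k|\le C .
\end{equation}
The same bounds hold with $f_k$ in place of $h_k$. Consequently,
\begin{equation}\label{SP}
\|\sS\chi(f_k)\|+|\sA\chi(f_k)|\le C_*,\qquad\|\sS(P^p)\|+|\sA(P^p)|\le C_*P^p .
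\end{equation}

\step{Step 3: the rare coordinates.}
We claim that, for every rare index $k$,
\begin{align}
\sA v_k&\le C\kappa\,r^2/w+C_*w+Cm\one_{B_\delta}(z),\label{Av}\\
\|\sS v_k-r_k\hat\theta_k\|&\le C\kappa r+C_*w.\label{Sv}
\end{align}
By \eqref{Sw} and \eqref{Sh},
\[
\|\sS g_k\|\le\frac C\kappa\big(\sqrt{h_k}\,w+h_kr\big),\qquad
|\sA g_k|\le\frac C\kappa\Big(w+\sqrt{h_k}\,r+h_k\frac{r^2}{w}\Big).
\]
As $h_k\le\kappa^2$ and $2\sqrt{h_k}\,r\le w+h_kr^2/w$, we obtain
\begin{equation}\label{Sg}
\|\sS g_k\|\le C(w+\kappa r),\qquad
|\sA g_k|+\frac{\|\sS g_k\|^2}{g_k}\le C\Big(\frac w\kappa+\kappa\frac{r^2}{w}\Big).
\end{equation}
The chain rule and \eqref{Su} give
\[
\sA v_k=\frac{g_k}{v_k}\sA g_k+\frac{\|g_k\sS u_k-u_k\sS g_k\|^2}{2v_k^3}
\le|\sA g_k|+\frac{\|\sS g_k\|^2}{g_k}+C\frac{h_kr^2}{g_k}+C\frac{g_k^2r_k^2}{v_k^3}.
\]
The first two terms are bounded in \eqref{Sg}, and $h_kr^2/g_k=\kappa r^2/w$. For the last term we use \eqref{r_bounds} and distinguish three cases.
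\begin{itemize}
\item If $z_k\ge\delta$, then $h_kr_k^2\le2u_k^2$, so that $g_k^2r_k^2/v_k^3\le2g_k/h_k=2w/\kappa$.
\item If $0<z_k<\delta$, then $g_k^2r_k^2/v_k^3\le m|u_k|g_k^2/v_k^3\le m$.
\item If $z_k=0$, then $r_k=0$.
\end{itemize}
This proves \eqref{Av}.

For \eqref{Sv}, we start from $\sS v_k=(u_k\sS u_k+g_k\sS g_k)/v_k$. By \eqref{Su} and \eqref{Sg},
\[
\Big\|\sS v_k-\frac{|u_k|}{v_k}r_k\hat\theta_k\Big\|\le C(w+\kappa r).
\]
Now $0\le1-|u_k|/v_k\le g_k/v_k$, and \eqref{r_bounds} gives $h_kr_k^2\le u_k^2+\delta|u_k|$. Since $\delta\le w$, we get
\[
\Big(\frac{g_kr_k}{v_k}\Big)^2\le\frac{g_k^2+\delta g_k}{h_k}=\frac{h_kw^2}{\kappa^2}+\frac{\delta w}{\kappa}\le\frac{2w^2}{\kappa},
\]
and \eqref{Sv} follows.

\step{Step 4: concavity absorbs the singular term.}
Let $\xi_k:=\chi(f_k)r_k$. From \eqref{Sw}, \eqref{SP}, \eqref{Av} and \eqref{Sv} we obtain
\begin{equation}\label{AV}
\begin{gathered}
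\sA V\le C\kappa\frac{r^2}{w}+C_*(w+r)+Cm\one_{B_\delta}(z),\\
\Big\|\sS V-\sum_k\xi_k\hat\theta_k\Big\|\le C\kappa r+C_*w .
\end{gathered}
\end{equation}
Suppose that some index is rare. Then $d\eps\le d\lambda_0m\le m/4$, so $|x|\ge|z|/2\ge m/4$. Every rare index then satisfies $x_k\le\lambda_0m\le4\lambda_0|x|\le c_0|x|$. Thus \ref{D2} applies and yields
\[
\Big\|\sum_k\xi_k\hat\theta_k\Big\|\ge\frac{c_0}{2}|\xi| .
\]
If no index is rare, then $\xi=0$ and this inequality is trivial.

Set $c_1:=(1-p)c_0^2/(64(1+2d))$. The constant $C$ in \eqref{AV} does not depend on $\kappa$, so we can now fix $\kappa$ such that $C\kappa\le\min(c_0/4,c_1/2)$. By \eqref{r_rare}, we then have $\|\sS V\|\ge c_0r/4-C_*w$, whence
\[
\|\sS V\|^2\ge\frac{c_0^2}{32}r^2-C_*w^2 .
\]
With \eqref{V_w} and \eqref{AV}, this gives
\begin{align*}
\sA(V^p)&=pV^{p-1}\Big(\sA V-\frac{1-p}{2V}\|\sS V\|^2\Big)\\
&\le pV^{p-1}\Big(-\frac{c_1}{2}\frac{r^2}{w}+C_*(w+r)+Cm\one_{B_\delta}(z)\Big).
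\end{align*}
By \eqref{SP} and the bound $\|\sS V\|\le C_*(w+r)$, the other two terms in $\sA(V^pP^p)$ are at most $C_*P^pV^{p-1}(w+r)$. Finally, Young's inequality bounds $C_*r-c_1r^2/(2w)$ by a constant multiple of $w$. Hence
\[
\sA(\Phi^p)\le C_*P^pV^{p-1}\big(w+m\one_{B_\delta}(z)\big),
\]
which implies \ref{G3}.
\end{proof}

\subsection{Stability with respect to the input}

Let $(t,x)\mapsto\sigma_t(x)$ be measurable, with $\sigma_t\in\D$ for each $t$. Let $I,J$ be progressively measurable $\C$-valued processes, almost surely integrable on $[0,T]$. We consider continuous adapted $\C$-valued processes $X,Y$, with possibly random initial values, such that
\begin{equation}\label{frozen}
dX_t=I_t\,dt+\sigma_t(X_t)\,dW_t,\qquad dY_t=J_t\,dt+\sigma_t(Y_t)\,dW_t .
\end{equation}
For $\eps>0$, set
\begin{equation}\label{mZ}
m_t:=|X_t|+|Y_t|+d\eps,\qquad Z_t:=|X_t-Y_t|\,m_t^{-\eta}.
\end{equation}
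The constant in the next estimate does not depend on the size of the inputs.

\begin{lemma}\label{lem:stab}
Let $0<q<p$. There is $C=C(d,L,c_0,\eta,q,T)$ such that, for all $\eps>0$ and all stopping times $\tau\le T$,
\[
\e\sup_{t\le\tau}Z_t^q\le C\,\e\Big(Z_0+\eps m_0^{-\eta}+\Gamma^\eta\int_0^\tau|I_t-J_t|\,m_t^{-\eta}dt\Big)^q,
\]
where $\Gamma:=\log\big(1+\eps^{-1}\int_0^\tau|I_t-J_t|\,dt\big)$.
\end{lemma}

\begin{proof}
By monotone convergence, we may assume that $m_t$ is bounded by a constant for $t<\tau$. Let
\[
\zeta_t:=\eps+\int_0^t|I_s-J_s|\,ds,\qquad\Phi_t:=\Phi(X_t+Y_t,X_t-Y_t,\zeta_t),
\]
with $\Phi$ as in Lemma \ref{lem:gauge}. We apply It\^o's formula to $\Phi_t^p$. The drift of $X+Y$ is $I+J\in\C$, and by \ref{G2} its contribution is nonpositive. By \ref{G1}, the drifts of $X-Y$ and $\zeta$ contribute at most $C\Phi_t^{p-1}m_t^{-\eta}d\zeta_t$. Moreover, \ref{G1} gives $\Phi_t^{p-1}\le C\zeta_t^{p-1}m_t^{\eta(1-p)}$. Using \ref{G3} for the It\^o correction, we obtain
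\[
e^{-Ct}\Phi_t^p\le\Phi_0^p+C\int_0^tm_s^{-\eta p}\zeta_s^{p-1}d\zeta_s+R^\delta_t+M_t ,
\]
where $M$ is a continuous local martingale starting at zero and
\[
R^\delta_t:=C\eps^{p-1}\int_0^tm_s^{1-\eta p}\one_{B_\delta}(X_s+Y_s)\,ds .
\]
H\"older's inequality gives
\[
\int_0^\tau m_s^{-\eta p}\zeta_s^{p-1}d\zeta_s\le\Big(\int_0^\tau m_s^{-\eta}d\zeta_s\Big)^p\Big(\int_0^\tau\frac{d\zeta_s}{\zeta_s}\Big)^{1-p}
=\Big(\Gamma^\eta\int_0^\tau m_s^{-\eta}d\zeta_s\Big)^p,
\]
because $1-p=\eta p$. We now apply \eqref{lenglart} with $a=q/p$. Since $Z_t\le C\Phi_t$ and $\Phi_0\le C(Z_0+\eps m_0^{-\eta})$, this yields the assertion with the additional term $C\,\e(R^\delta_\tau)^{q/p}$ on the right. As $\delta\to0$, the function $\one_{B_\delta}$ tends to zero at every point of $\C$. The additional term therefore vanishes by dominated convergence.
\end{proof}

We also record an identity for the total mass. Since $|\cdot|$ is additive on $\C$ and $\|\sigma_t^k(x)\|\le L\sqrt d\,|x|$, It\^o's formula gives
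\begin{equation}\label{logmass}
\log\frac{m_t}{m_0}=\int_0^t\frac{|I_s+J_s|}{m_s}\,ds+Q_t-\frac12\langle Q\rangle_t .
\end{equation}
Here $Q$ is a continuous martingale with $Q_0=0$ and $\langle Q\rangle_t\le C(d,L)\,t$.

\section{Well-posedness of the network}\label{sec:well}

Assumptions \ref{ass:mig}--\ref{ass:noise} are in force in this section.

\subsection{A priori bounds}

Let $X$ solve \eqref{state}. The process $\hat X^i_t:=e^{Lt}X^i_t$ satisfies an equation of the form \eqref{frozen}. Its diffusion coefficient is $e^{Lt}\sigma_i(e^{-Lt}\,\cdot)$, which lies in $\D$ by \eqref{scaling}. Its input is
\[
I^i_t:=\sum_jA_{ij}\hat X^j_t+e^{Lt}\big(b_i(X^i_t)+LX^i_t\big).
\]
By \ref{M1} and \eqref{b_pos}, we have $I^i_t\in\C$ and
\begin{equation}\label{input}
c_0\sum_ja_{ij}|\hat X^j_t|\le|I^i_t|\le\sum_ja_{ij}|\hat X^j_t|+2L|\hat X^i_t|+Le^{LT}.
\end{equation}
If $Y$ is a second solution, with inputs $J^i$, then
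\begin{equation}\label{input_diff}
|I^i_t-J^i_t|\le\sum_ja_{ij}|\hat X^j_t-\hat Y^j_t|+2L|\hat X^i_t-\hat Y^i_t| .
\end{equation}

\begin{lemma}\label{lem:moment}
Every solution from $\mathbf x\in E$ satisfies
\[
\sum_i\phi_i\,\e\Big(\sup_{t\le T}|\hat X^i_t|+\int_0^T|I^i_t|\,dt\Big)\le C(d,L,T)\,(1+|\mathbf x|_\phi).
\]
\end{lemma}

\begin{proof}
We have $|\hat X^i_t|=|x^i|+\int_0^t|I^i_s|\,ds+M^i_t$, where $M^i$ is a local martingale with $d\langle M^i\rangle_t\le C|\hat X^i_t|^2dt$. By localization and Fatou's lemma, for every stopping time $\rho\le T$,
\begin{equation}\label{first}
\e|\hat X^i_\rho|\le|x^i|+\e\int_0^\rho|I^i_s|\,ds .
\end{equation}
Let $\rho_l$ be the first time at which $\int_0^t|\hat X_s|_\phi\,ds$ reaches $l$. Summing \eqref{first} against $\phi_i$ and using \eqref{input} and \eqref{weights}, we get
\[
\e|\hat X_{t\wedge\rho_l}|_\phi\le|\mathbf x|_\phi+C\,\e\int_0^{t\wedge\rho_l}(1+|\hat X_s|_\phi)\,ds<\infty .
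\]
Gronwall's lemma and the limit $l\to\infty$ give $\sup_t\e|\hat X_t|_\phi\le C(1+|\mathbf x|_\phi)$. Hence the numbers $H_i:=|x^i|+\e\int_0^T|I^i_s|\,ds$ satisfy $\sum_i\phi_iH_i\le C(1+|\mathbf x|_\phi)$.

Now let $\rho\le T$ be a stopping time up to which $\hat X^i$ is bounded. The Burkholder--Davis--Gundy and Young inequalities give
\[
\e\sup_{t\le\rho}|\hat X^i_t|\le H_i+\frac12\e\sup_{t\le\rho}|\hat X^i_t|+C\int_0^T\e|\hat X^i_t|\,dt .
\]
By \eqref{first}, the last integral is at most $TH_i$. Removing the localization, we conclude that $\e\sup_{t\le T}|\hat X^i_t|\le CH_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first prove \eqref{holder}, which contains pathwise uniqueness. Put $\vartheta:=\min(\alpha,1-q)$, and choose $\eta>0$ so small that
\begin{equation}\label{eta}
q(1+\eta)<1,\qquad q(1-\eta)\ge\alpha,\qquad3\eta\le\vartheta(1-\beta).
\end{equation}
In particular $\eta<1/3$. Let $\eps\in(0,1/e]$ and $\ell:=\log(1/\eps)\ge1$. For each site $i$, define $m^i$ and $Z^i$ by \eqref{mZ} from the pair $(\hat X^i,\hat Y^i)$. Set
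\[
K_i:=1+\sup_{t\le T}\big(|\hat X^i_t|+|\hat Y^i_t|\big)+\int_0^T|I^i_t+J^i_t|\,dt .
\]
Then $Z^i_t\le K_i$, and Lemma \ref{lem:moment} gives $\sum_i\phi_i\,\e K_i\le C$. Here and below, constants do not depend on $\eps$ or on $i$.

\step{Step 1: localization at each site.}
Let $\tau_i$ be the first time $t\le T$ at which
\[
\int_0^t|I^i_s+J^i_s|\,ds\ge\frac1\eps\qquad\text{or}\qquad\int_0^t\frac{|I^i_s+J^i_s|}{m^i_s}\,ds\ge4\ell,
\]
with $\tau_i=\infty$ if there is no such time. On the event $\{K_i<1/\eps\}$ the first alternative does not occur, and $m^i_T/m^i_0\le1+\eps^{-2}\le e^{3\ell}$. If $\tau_i\le T$ on this event, then \eqref{logmass} forces $-Q_T+\frac12\langle Q\rangle_T\ge\ell$. Since $\langle Q\rangle_T\le C$, we have $\e\exp(-Q_T+\frac12\langle Q\rangle_T)\le C$. Markov's inequality therefore gives
\[
\p(\tau_i\le T)\le\eps\,\e K_i+Ce^{-\ell}\le C\eps\,\e K_i .
\]
By H\"older's inequality,
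\begin{equation}\label{bad}
\e\big(K_i^q\one_{\tau_i\le T}\big)\le(\e K_i)^q\,\p(\tau_i\le T)^{1-q}\le C\eps^{\vartheta}\,\e K_i .
\end{equation}

\step{Step 2: one time step.}
Fix an interval $[s,s+\Delta]\subset[0,T]$, and let $Z^j_*$ be the supremum of $Z^j$ over it. Fix $i$ and put $\tau:=(\tau_i\vee s)\wedge(s+\Delta)$. The lower bound in \eqref{input}, together with $a_{ij}\le L$ and $d\eps\le m^i_t$, gives
\[
a_{ij}m^j_t\le c_0^{-1}|I^i_t+J^i_t|+Lm^i_t .
\]
Hence $\int_s^\tau a_{ij}m^j_t/m^i_t\,dt\le C\ell$ for every $j$. By H\"older's inequality in time,
\[
\int_s^\tau a_{ij}\Big(\frac{m^j_t}{m^i_t}\Big)^\eta dt\le C\,a_{ij}^{1-\eta}\Delta^{1-\eta}\ell^\eta .
\]
Inserting this into \eqref{input_diff}, we find
\[
\int_s^\tau|I^i_t-J^i_t|\,(m^i_t)^{-\eta}dt\le C\Delta^{1-\eta}\ell^\eta\Big(Z^i_*+\sum_ja_{ij}^{1-\eta}Z^j_*\Big).
\]
We apply Lemma \ref{lem:stab} with initial time $s$. The definition of $\tau_i$ gives $\Gamma\le3\ell$, and \eqref{eta} gives $(\eps(m^i_s)^{-\eta})^q\le\eps^\vartheta$. On the event $\{\tau_i>T\}$ we have $\tau=s+\Delta$, and on its complement we use \eqref{bad}. As $a\mapsto a^q$ is subadditive, we arrive at
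\begin{multline*}
\e(Z^i_*)^q\le C\,\e(Z^i_s)^q+C\eps^\vartheta\,\e K_i\\
+C\big(\Delta^{1-\eta}\ell^{2\eta}\big)^q\Big(\e(Z^i_*)^q+\sum_ja_{ij}^{q(1-\eta)}\,\e(Z^j_*)^q\Big).
\end{multline*}
Multiply by $\phi_i$ and sum over $i$, using \eqref{weights} with $\alpha'=q(1-\eta)$. The sum on the left is finite, because $Z^i_*\le K_i$. Hence there is $c>0$, independent of $\eps$, such that the last term can be absorbed whenever $\Delta^{1-\eta}\ell^{2\eta}\le c$. For such $\Delta$,
\begin{equation}\label{onestep}
\sum_i\phi_i\,\e(Z^i_*)^q\le C\Big(\sum_i\phi_i\,\e(Z^i_s)^q+\eps^\vartheta\Big).
\end{equation}

\step{Step 3: iteration.}
The interval $[0,T]$ is a union of at most $C\ell^{2\eta/(1-\eta)}$ consecutive intervals on which \eqref{onestep} holds. Since $2\eta/(1-\eta)<1$, the constant produced by iterating \eqref{onestep} and summing over these intervals is at most
\[
\exp\big(C\ell^{2\eta/(1-\eta)}\big)\le Ce^{\eta\ell}=C\eps^{-\eta}.
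\]
Let $D_0:=\sum_i\phi_i|x^i-y^i|^q$. As $(Z^i_0)^q\le\eps^{-\eta}|x^i-y^i|^q$, we obtain
\[
\sum_i\phi_i\,\e\sup_{t\le T}(Z^i_t)^q\le C\eps^{-2\eta}(D_0+\eps^\vartheta).
\]
On the event $\{K_i<1/\eps\}$ we have $|X^i_t-Y^i_t|\le C\eps^{-\eta}Z^i_t$. On its complement we use $|X^i_t-Y^i_t|^q\le K_i^q\le\eps^{1-q}K_i$. Thus
\[
\sum_i\phi_i\,\e\sup_{t\le T}|X^i_t-Y^i_t|^q\le C\eps^{-3\eta}(D_0+\eps^\vartheta)\le C\eps^{-\vartheta(1-\beta)}(D_0+\eps^\vartheta).
\]
If $D_0=0$, we let $\eps\to0$ and conclude that $X=Y$. If $0<D_0\le e^{-\vartheta}$, we take $\eps=D_0^{1/\vartheta}$. If $D_0>e^{-\vartheta}$, we take $\eps=1/e$ and use $D_0\le L+2R$. In each case \eqref{holder} follows.

\step{Step 4: existence.}
We use the standard finite-volume approximation, as in \cite{SS,DP98}. Let $\Lambda_l\uparrow\Lambda$ be finite sets. Restrict \eqref{state} to the sites of $\Lambda_l$, and evaluate all coefficients at the componentwise positive parts of the unknowns. These coefficients are continuous with linear growth, so there is a weak solution $X^{(l)}$. While a coordinate is negative, its noise vanishes and its drift is nonnegative, by \ref{M1} and Assumption \ref{ass:face}. No coordinate can therefore become negative. We set $X^{(l),i}=0$ for $i\notin\Lambda_l$. Lemma \ref{lem:moment}, applied on $\Lambda_l$, gives
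\begin{equation}\label{uniform}
\sup_l\sum_j\phi_j\,\e\sup_{t\le T}|X^{(l),j}_t|<\infty .
\end{equation}

Fix $i$. By \ref{M2}, $a_{ij}/\phi_j\le La_{ij}^{1-\alpha}/\phi_i$. This ratio is bounded in $j$, and it tends to zero as $j$ leaves finite sets, since $\sum_ja_{ij}<\infty$. Together with \eqref{uniform}, this has two consequences. First, the suprema in time of the drift and diffusion coefficients of $X^{(l),i}$ are bounded in $L^1$, so $(X^{(l),i})_l$ is tight in $C([0,T];\C)$. Second, the series $\sum_jA_{ij}X^{(l),j}$ converges in $L^1(\Omega;C([0,T];\R^d))$, uniformly in $l$.

Take a subsequence along which $(X^{(l),i},W^i)_{i\in\Lambda}$ converges in law for the product topology. The coefficients are continuous, and the series can be truncated uniformly in $l$. Hence the limit solves the joint local martingale problem for $(X,W)$, and so it satisfies \eqref{state}. Fatou's lemma and \eqref{uniform} give the required integrability. We have thus constructed a weak solution.

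By the Yamada--Watanabe principle \cite{YW}, in the general form of \cite{Ku}, weak existence and pathwise uniqueness imply strong existence and uniqueness in law. This completes the proof.\hfill$\square$

\section{Propagation of chaos: proof of Theorem \ref{thm:chaos}}\label{sec:chaos}

All constants in this section are independent of $N$. Linear growth and Gronwall's lemma give
\begin{equation}\label{second}
\e\sup_{t\le T}|X^{N,i}_t|^2+\e\sup_{t\le T}|Y^i_t|^2\le C .
\end{equation}
The drifts cancel in the empirical mean, so that $\overline X^N_t-x=\frac1N\sum_j\int_0^t\sigma(X^{N,j}_s)\,dW^j_s$. By Doob's inequality, the random variable $G:=\sqrt N\sup_{t\le T}|\overline X^N_t-x|$ satisfies $\e G^2\le C$.

Fix $q'\in(q,1)$. Choose $\eta\in(0,1)$ so small that $q'(1+\eta)<1$ and $\eta':=\eta qq'/(q'-q)\le2$. The processes $e^{\mu t}X^{N,i}_t$ and $e^{\mu t}Y^i_t$ satisfy \eqref{frozen} with inputs
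\[
I_t=\mu e^{\mu t}\,\overline X^N_t,\qquad J_t=\mu e^{\mu t}x .
\]
Take $\eps:=N^{-1/2}$, and define $m$ and $Z$ by \eqref{mZ}. Then $\int_0^T|I_t-J_t|\,dt\le C\eps G$, and hence $\Gamma\le CG$.

By \eqref{logmass}, we have $m_t\ge2|x|\exp(Q_t-\frac12\langle Q\rangle_t)$. Since $\langle Q\rangle_T\le C$, every moment of $\Theta:=\sup_{t\le T}m_t^{-\eta}$ is bounded uniformly in $N$. Lemma \ref{lem:stab} and the Cauchy--Schwarz inequality now give
\[
\e\sup_{t\le T}Z_t^{q'}\le C\eps^{q'}\,\e\big(1+G^{1+\eta}\Theta\big)^{q'}\le C\eps^{q'} .
\]
Finally, $|X^{N,i}_t-Y^i_t|\le Z_tm_t^\eta$. By H\"older's inequality and \eqref{second},
\[
\e\sup_{t\le T}|X^{N,i}_t-Y^i_t|^q\le\Big(\e\sup_{t\le T}Z_t^{q'}\Big)^{q/q'}\Big(\e\sup_{t\le T}m_t^{\eta'}\Big)^{1-q/q'}\le CN^{-q/2},
\]
as claimed.\hfill$\square$

\end{document}
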